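\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\nit}{\noindent}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Damk\"ohler's Laws for Front Speeds in a Steady Random Flow with Kolmogorov Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
KPP and ignition fronts are studied in a steady, isotropic, mean zero Gaussian flow in three dimensions, with H\"older exponent $\alpha\in[1/3,1/2)$. The value $\alpha=1/3$ gives the Kolmogorov spectrum. For molecular diffusivity $\kappa\le1$ and any reaction rate $\mu$, the almost sure spreading speed is proved to be of order $\sqrt{\kappa\mu}+\min(1,\sqrt\mu)$, with constants independent of both parameters. This contains the two laws proposed by Damk\"ohler in 1940, and it is uniform in the Reynolds number when the spectrum has a viscous cutoff. At fixed chemistry, the speed in a flow of amplitude $A$ is of order $\sqrt A$. Thus neither the linear law for random shears nor Yakhot's law $A/\sqrt{\log A}$ holds. The proof uses a local Poincar\'e inequality that holds for all functions at once, with a random constant that is tight as $\kappa\to0$.
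\end{abstract}

\section{Introduction}
How fast a reaction front crosses a stirred fluid is a basic question of combustion theory and of the analysis of reaction-diffusion-advection equations (see \cite{Xi} and its references). In periodic flows of large amplitude $A$, the answer depends on the streamlines. The speed grows linearly in shear and percolating flows \cite{CKOR,KR}, and like $A^{1/4}$ in planar cellular flows \cite{NR}. In the plane it is comparable to the square root of the effective diffusivity \cite{Zl}.

For random flows, Yakhot \cite{Ya} predicted growth like $A/\sqrt{\log A}$. Nolen and Xin \cite{NX1} asked how much of the deterministic theory survives randomness. They proved that the linear law holds on average for random shears in channels, and left non-shear flows for later study. KPP speeds in such flows are known to exist under boundedness assumptions \cite{NX2}, and they have been computed \cite{ZWXZ}. The oldest prediction is that of Damk\"ohler \cite{Da}. A fast reaction should propagate at the rms velocity. A slow one should propagate at the laminar speed, with the molecular diffusivity replaced by an eddy diffusivity. Simulations support this picture \cite{BHB}.

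Here we prove both of Damk\"ohler's laws in a frozen Gaussian flow, the model of turbulent transport studied by Kraichnan \cite{Kr}. The equation is
\be
u_t=\kappa\Delta u+V\cdot\nabla u+\mu f(u),\qquad x\in\R^3. \label{rd}
\ee
The outer scale and the rms velocity are of order one, so $1/\kappa$ is the P\'eclet number and $\mu$ is the Damk\"ohler number. The reaction $f\in C^1[0,1]$ is nonnegative, vanishes at $0$ and $1$, and is positive on $(u_*,1)$ for some $u_*<1$. Both KPP and ignition reactions are allowed.

Let $\phi\in C_c^\infty(B_{1/2})$ be radial with $\int\phi\ne0$, and let $W$ be an $\R^3$-valued white noise on $(0,1)\times\R^3$. Put
\be
\Psi^{a,b}(x)=\int_a^b\!\!\int_{\R^3}\rho^{\alpha-1}\phi\Big(\frac{x-y}\rho\Big)W(d\rho,dy),\qquad V^{a,b}=\curl\Psi^{a,b}. \label{flow}
\ee
The flow is $V=V^{\rho_*,1}$, with potential $\Psi=\Psi^{\rho_*,1}$. It is stationary, isotropic and incompressible, and has range of dependence one. Its energy spectrum is of order $k^{-1-2\alpha}$ for $1\ll k\ll1/\rho_*$. The cutoff $\rho_*$ may be any number in $[0,\kappa^{1/(1+\alpha)}]$. For $\rho_*>0$ the flow is smooth, and the restriction says that the Schmidt number is at most one. We show that the front speed is of order
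\be
\sigma=\sqrt{\kappa\mu}+\min(1,\sqrt\mu). \label{sigma}
\ee

Averaged estimates on a passive scalar do not suffice for this. A front selects favorable paths in one realization of the flow, and a single invariant surface could stop it. We therefore prove that, on a typical cube, every function that is nearly conserved by the flow is nearly constant.

The mechanism is sweeping. Large eddies carry particles past small ones, which then act like a velocity field that is white in time. This was understood in the physics literature \cite{CG,TD,EB}. White noise limits for pairs of particles are proved in \cite{Fa}, and anomalous dissipation in the white noise model in \cite{Ro}. The closest rigorous work on steady fields is by Colombo, Hess-Childs and Rowan \cite{CHR}. They reduce the swept motion to a time dependent problem, prove uniqueness of trajectories away from zeros for $\alpha>1/2$, and construct examples of nonuniqueness for $\alpha<1/2$ in dimension at least four. Renormalized diffusivities are obtained in \cite{AV} for specially built flows, and in \cite{ABK} for random fields of negative regularity. We also use the comparison of reaction with dissipation from \cite{CKOR}, exponential weights as in \cite{Ag}, a covering argument of Talagrand \cite{Ta}, and a determinant potential familiar from sequential estimation \cite{APS}.

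The plan is as follows. Section 2 states the speed law and derives it from the Poincar\'e inequality. Section 3 proves a version of that inequality in a nearly uniform stream. Section 4 extends it across the zeros of the flow. Section 5 lists what remains open.

\section{Front Speed Bounds}
Throughout, $1/3\le\alpha<1/2$. Constants $c,C$ depend only on $\alpha,\phi,f$. In this section, $K$ may also depend on $\kappa$, $\mu$ and the realization.

\begin{theo}[Damk\"ohler's Laws]\label{main}
There are $c,C>0$ with the following property. Let $0<\kappa\le1$, $\mu>0$, $0\le\rho_*\le\kappa^{1/(1+\alpha)}$, and let $\sigma$ be given by (\ref{sigma}). Almost surely there is $R_*<\infty$ such that every solution of (\ref{rd}) whose initial data are continuous, compactly supported, between $0$ and $1$, and equal to $1$ on $B_{R_*}$, satisfies
\[
\lim_{t\to\infty}\ \inf_{|x|\le c\sigma t}u(t,x)=1,\qquad \lim_{t\to\infty}\ \sup_{|x|\ge C\sigma t}u(t,x)=0 .
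\]
\end{theo}

Taking $\kappa=\mu=1/A$ and rescaling time gives the large amplitude law.

\begin{cor}[Square Root Growth]
Let $\rho_*=0$ and $A\ge1$. Such solutions of $u_t=\Delta u+AV\cdot\nabla u+f(u)$ almost surely spread at speeds between $c\sqrt A$ and $C\sqrt A$.
\end{cor}

Write $L=\kappa\Delta+V\cdot\nabla$, $Q_t=(-t,t)^3$, and
\[
\Var_E g=\inf_m\int_E|g-m|^2,\qquad \cE_E(g)=\int_E\kappa|\nabla g|^2+|Lg|^2 .
\]
The usual Poincar\'e inequality bounds $\Var$ by $C\cE/\kappa$. We call it the molecular inequality. The flow removes the factor $1/\kappa$.

\begin{prop}\label{poin}
Let $\cC$ be the least constant such that $\Var_{Q_1}g\le\cC\,\cE_{Q_2}(g)$ for all $g\in H^2_{\rm loc}(Q_2)$. Then $P(\cC>t)\le Ce^{-t^c}$, uniformly in $\kappa$ and $\rho_*$.
\end{prop}

The proof occupies Sections 3 and 4. Call $z\in\Z^3$ {\it good} if the constant $\cC$ for the cubes centered at $z$, and the suprema of $|V|$ and $|\Psi|$ on $z+Q_2$, are at most $M$. These events have finite range of dependence. We fix $M$, independent of $\kappa$ and $\rho_*$, so large that bad sites are rare enough for the Peierls estimates below. We also use that almost surely $|V|+|\Psi|\le K\log(2+|x|)$, and that $V\cdot\nabla g=\dv(\Psi\times\nabla g)$.

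\begin{lem}\label{lone}
If $z$ is good and $g$ is $C^2$ with $0\le g\le1$, then
\[
\Var_{z+Q_1}g\le C\int_{z+Q_2}\kappa|\nabla g|^2+|Lg| .
\]
\end{lem}

\nit{\it Proof:} Solve $(1-L)\tilde g=g$ in $z+Q_2$ with boundary values $g$, and let $e=\tilde g-g$. The maximum principle gives $|e|\le1$. Since $(1-L)e=Lg$, we have $\|e\|_2^2+\kappa\|\nabla e\|_2^2\le\|Lg\|_1$. Now apply the Poincar\'e inequality to $\tilde g$, for which $L\tilde g=e$. \hfill$\Box$

\begin{lem}\label{spread}
There are $\ep_0,C_1>0$ such that almost surely the following holds for all large $R$. Let $0\le u\le1$ be a classical solution of $u_t=Lu+\mu f(u)+S$ with $S\ge0$, and let $u(0,\cdot)\ge1-\ep_0$ on $B_{R^{3/4}}$. Take either
\begin{itemize}
\item[(a)] $T=C_1R/\sqrt{\kappa\mu}$, or
\item[(b)] $T=C_1R/\sqrt\mu$, provided that $\mu\le1$ and $u_t\ge0$.
\end{itemize}
Then $u\ge1-o(1)$ on $[T/2,T]\times B_R$ as $R\to\infty$, uniformly in $u$.
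\end{lem}

\nit{\it Proof:} Let $\ell=R^{0.51}$. Let $\avg{\cdot}$ denote convolution with the probability density proportional to $e^{-|x|/\ell}$, evaluated at points $|x|\le2R$. Put
\[
\Phi(u)=u-u^2/4,\qquad J=\avg{\kappa|\nabla u|^2+\mu f(u)+S}.
\]
We have $\partial_t\Phi(u)=L\Phi(u)+\frac\kappa2|\nabla u|^2+\Phi'(u)(\mu f+S)$. Writing $L$ in divergence form and using Cauchy--Schwarz gives
\be
\partial_t\avg{\Phi(u)}\ge J/4-K\ell^{-2}\log^2R . \label{bal}
\ee
Hence $\int_0^TJ\,dt\le C$, and $\avg{\Phi(u)}$ can decrease by only $o(1)$ during $[0,T]$.

Fix $u_*<u_1<u_2<1$. Let $G$ be smooth and nondecreasing, equal to $0$ below $u_1$ and to $1$ above $u_2$, and let $m=\avg{G(u)}$. Take $\ep_0=(1-u_2)/10$. Since $f\ge c$ on $[u_1,u_2]$,
\be
\avg{|\nabla G(u)|}\le CJ/\sqrt{\kappa\mu}. \label{ckor}
\ee
The $L^1$ Poincar\'e inequality for the weight then gives $\avg{|G(u)-m|}\le K\ell J$. Also $\avg{f(u)}\le J/\mu$. So for fixed $c',\ep>0$,
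\be
m\ge c'\ \text{ and }\ J\le R^{-0.98}\quad\Longrightarrow\quad\avg{1_{\{u\le1-\ep\}}}\le K_\ep R^{-0.47}. \label{dich}
\ee

We claim that for each $|x|\le R$, the hypothesis of (\ref{dich}) holds at some time before $T/4$. The condition on $J$ fails only on a set of times of measure $CR^{0.98}$, so we need only consider $m$.

In case (a), (\ref{bal}) gives $m(t,0)\ge3/4$ for all $t\le T$. By (\ref{ckor}),
\[
\int_0^T|m(t,x)-m(t,0)|\,dt\le CR/\sqrt{\kappa\mu}.
\]
Thus $m(t,x)\ge1/2$ outside a set of times of measure $T/8$, if $C_1$ is large.

In case (b), put $j_z=\int_{z+Q_2}\kappa|\nabla u|^2+|Lu|+\mu f(u)$. At a good site,
\be
\int_{z+Q_1}|G(u)-G(\bar u)|\le Cj_z/\sqrt\mu, \label{loc}
\ee
where $\bar u$ is the mean of $u$ on $z+Q_1$. Indeed, $\Var u\le Cj_z$ by Lemma \ref{lone}. If $\bar u$ is outside a small fixed neighborhood of $[u_1,u_2]$, the left side of (\ref{loc}) is at most $C\Var u$. If it is inside, then either $\Var u\ge c$ or $\int f(u)\ge c$. In both cases $j_z\ge c\mu$, and the left side is at most $C\sqrt{j_z}\le Cj_z/\sqrt\mu$.

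Because $u_t\ge0$, we have $|Lu|\le u_t+\mu f+S$. Hence $e_z=\int_0^Tj_z\,dt$ has sum at most $C\ell^3$ over any cube of side $\ell$. We may assume that $x\in\Z^3$ and $|x|\ge\ell$, since $m$ changes by at most a bounded factor under unit shifts of $x$, and $u\ge u_2$ on $B_{R^{3/4}}$. Use a lattice with first axis along $x$, and consider the tube $[0,|x|]\times[0,\ell]^2$. By Menger's theorem and a Peierls estimate, each planar slice of the tube has at least $\ell/2$ disjoint lengthwise crossings by good sites, except with probability $CRe^{-c\ell}$. By Borel--Cantelli this holds for all $x$ and all large $R$.

On at least half of these crossings, the sum of $e_z$ is at most $CR$. Let $G_z(t)$ be the mean of $G(u)$ on $z+Q_1$. It equals $1$ at the start of a crossing. Summing (\ref{loc}) along the crossing gives $\int_0^T(1-G_z)\,dt\le CR/\sqrt\mu$ at each of its sites. By monotonicity in time, $G_z\ge1/2$ for $t\ge T/8$ if $C_1$ is large. At least $c\ell^3$ such sites lie within distance $C\ell$ of $x$. So $m(t,x)\ge c'$ for $t\ge T/8$, and the claim is proved.

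By (\ref{dich}) and (\ref{bal}), $\avg{\Phi(u)}\ge\Phi(1)-o(1)$ on $[T/4,T]$, and so $m\ge1/2$ there. Given $t\in[T/2,T]$, choose $\tau\in[R^{0.99},2R^{0.99}]$ with $J(t-\tau,x)\le R^{-0.98}$. Let $X$ be the diffusion generated by $L$. The function $(1-\ep-u)_+$ is a subsolution of $\partial_t-L$. Nash's bound $C(\kappa\tau)^{-3/2}$ on the heat kernel holds for every incompressible drift, so (\ref{dich}) gives
\[
(1-\ep-u(t,x))_+\le K_\ep\tau^{-3/2}\ell^3R^{-0.47}+P_x(|X_\tau-x|\ge\ell).
\]
The first term tends to zero. For the second, cut off $\Psi$ outside $B_{R^2}$, which the diffusion leaves with negligible probability. Nash's moment bound \cite{Na,Os} states that
\[
E_x|X_\tau-x|\le C_\kappa(1+\|\Psi\|_\infty)^2\sqrt\tau .
\]
The right side is at most $KR^{0.495}\log^2R=o(\ell)$. \hfill$\Box$

\medskip
\nit{\it Proof of Theorem \ref{main}:}

{\it Lower bound.} Given a large time $t$, choose $R$ with $T=t$. Apply Lemma \ref{spread} in succession with the radii $\dots,R^{9/16},R^{3/4},R$, beginning with one in $[R_*,R_*^{4/3}]$. All steps but the last take total time $o(t)$. Case (a) thus gives spreading at speed $c\sqrt{\kappa\mu}$.

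It remains to obtain the speed $c\min(1,\sqrt\mu)$. By comparison we may assume $\mu\le1$. Let $\chi$ be a cutoff equal to $1$ on $B_{R_*+1}$. Let $\underline u$ solve the equation with zero initial data and source $S=N\chi\,(1-\ep_0/2-\underline u)_+$. Then $\underline u_t\ge0$, and $\underline u(1,\cdot)\ge1-\ep_0$ on $B_{R_*}$ if $N$ is large. By case (b), $\underline u$ spreads at speed $c\sqrt\mu$. We already know that $u\to1$ locally uniformly. So after some time $t_0$, $u$ solves the same equation as $\underline u$, and $u(t_0+t,\cdot)\ge\underline u(t,\cdot)$.

{\it Upper bound.} Let $d(x)$ be the infimum, over paths from $0$ to $x$, of the length spent outside the cubes $z+Q_2$ with $z$ bad. A Peierls estimate gives $d(x)\ge c|x|$ for large $|x|$, almost surely. Let $\varphi$ be $\min(d,n)$ mollified at scale $1/2$. Then $\nabla\varphi$ is bounded, has compact support, and vanishes on $z+Q_1$ for bad $z$.

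Solve $(\mu-L)p=\mu1_{B_1}$ in a large ball with zero boundary values. Put $\psi=e^{\lambda\varphi}p$, where $\lambda=c_1\mu/\sigma$ and $c_1$ is small. Then
\be
\mu\|\psi\|^2+\kappa\|\nabla\psi\|^2=\kappa\lambda^2\|\psi\nabla\varphi\|^2-\lambda\int\psi^2\,V\cdot\nabla\varphi+\mu\int_{B_1}e^{\lambda\varphi}\psi . \label{agmon}
\ee
The first term on the right is at most $Cc_1^2\mu\|\psi\|^2$. If $\mu\ge1$, the second is at most $Cc_1\mu\|\psi\|^2$, since $|V\cdot\nabla\varphi|\le C$.

Suppose $\mu\le1$, so that $\lambda\le c_1\sqrt\mu$. Take a partition of unity $\zeta_z$ subordinate to the cubes $z+Q_1$. Then $V\cdot\nabla\varphi=\sum_z\dv(\zeta_z\Psi\times\nabla\varphi)$. Each summand is bounded, has mean zero, and vanishes unless $z$ is good. Its integral against $\psi^2$ is therefore at most $C\|\psi\|_{L^2(z+Q_1)}(\Var_{z+Q_1}\psi)^{1/2}$. The Poincar\'e inequality for $p$ gives
\[
\Var_{z+Q_1}\psi\le C\int_{z+Q_2}\kappa|\nabla\psi|^2+\mu\psi^2+1_{B_1}.
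\]
So the second term in (\ref{agmon}) is at most $C\lambda\|\psi\|(\sqrt\kappa\|\nabla\psi\|+\sqrt\mu\|\psi\|+1)$.

In both cases $\|\psi\|\le K$ for small $c_1$, uniformly in the ball and in $n$. In the limit we obtain $p>0$ on $\R^3$ with $Lp\le\mu p$. Local boundedness estimates, whose constants are polynomial in $|V|/\kappa$, give $p(x)\le Ke^{-c\lambda|x|}$. Finally $f(u)\le Cu$, so $u$ is bounded by a multiple of $e^{C\mu t}p$. This gives the speed $C\mu/\lambda=C\sigma/c_1$. \hfill$\Box$

\section{Mixing in a Nearly Uniform Stream}
\begin{prop}\label{sweep}
There are $c,C_0>0$ such that the following holds for small $\ep$. Let $\kappa>0$ and $\rho_*^{1+\alpha}\le\min(1,\kappa/\ep)$. Let $U$ be deterministic and incompressible, with $\|U-e_1\|_{C^4(B_{20})}\le\ep^{1/2}$. Define $L$ and $\cE$ with the flow $U+\ep V^{\rho_*,1}$. With probability at least $1-e^{-c/\ep}$, every $g\in H^2(B_{12})$ satisfies
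\[
\Var_{B_1}g\le\ep^{-C_0}\cE_{B_{12}}(g)+e^{-c/\ep}\Var_{B_{12}}g .
\]
\end{prop}

By the molecular inequality, and since $C_0$ is chosen last, we may assume that $\kappa$ is smaller than any given power of $\ep$.

\subsection{The Cross-Stream Problem}
Put $\xi=1+2\alpha$ and $\gamma=1-2\alpha$, and define $r_0$ by $\ep^2r_0^\xi=\kappa$. Fix $\vartheta\in(\gamma,\gamma/(1-\alpha))$, then a small $\eta>0$, and then $\beta<\alpha$ with $\alpha-\beta$ much smaller than $\eta$. In particular $\vartheta>1-2\beta$ and $\vartheta(1-\beta)<\gamma$.

Write $x=(s,y)$ with $y\in\R^2$. Cut off a vector potential of $U-e_1$ outside $B_{15}$, and make $U$ and the noise periodic in $y$ with period $64$. The law of the flow in $B_{12}$ is unchanged.

Let $\rho_j=2^{-j}$. Split the potential (\ref{flow}) into independent pieces $\psi_{j,q}$, coming from the noise in $(\rho_j,2\rho_j]\times q$, where $j\ge1$ and $q$ is a grid cube of side $\rho_j$. Each piece is supported in a cube of side $3\rho_j$. Replace it by zero if $\rho_j^m\|\nabla^m\psi_{j,q}\|_\infty>\ep^{-1/2}\rho_j^{1+\beta}$ for some $m\le4$. By Gaussian tail bounds, no piece meeting $B_{12}$ is changed, except with probability $e^{-c/\ep}$. The modes $w_j=\ep\curl\sum_q\psi_{j,q}$ are now sums of independent symmetric pieces, and
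\[
|\nabla^mw_j|\le C\ep^{1/2}\rho_j^{\beta-m},\qquad m\le3 .
\]
For $\rho_j\ge\rho_*$, the covariance of $w_j$ is $\ep^2C_j(x-x')+O(\rho_j^{10})$ in $C^1$, where $C_j$ is the covariance of $V^{\rho_j,2\rho_j}$. It is even and symmetric, is supported in $B_{2\rho_j}$, and is defined for all $j\in\Z$ by scaling.

Let $J$ be the least $j$ with $\rho_j^{1+\beta}\le\kappa$. Put
\[
v_j=U+\sum_{i\le j}w_i,\quad v=v_J,\quad a=v\cdot e_1,\quad F(v)=\frac{v_\perp}{v\cdot e_1},\quad b=F(v).
\]
Then $b=\sum_{j=0}^Jb_j$, with $b_0=F(U)$ and $b_j=F(v_j)-F(v_{j-1})$. We have $|\nabla^mb_j|\le C\rho_j^{\beta-m}$ for $m\le2$. Also $b_j=F'(v_{j-1})w_j+n_j$, with $|\nabla^mn_j|\le C\rho_j^{2\beta-m}$ for $m\le1$.

We treat $s$ as time. Until the last step of the proof, $\nabla$ acts on $y$. Consider
\be
a(\partial_s+b\cdot\nabla)\theta=\kappa\nabla\cdot(a\nabla\theta),\qquad dY=(b+\kappa\nabla\log a)\,ds+\sqrt{2\kappa}\,dB . \label{par}
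\ee
Since $\dv v=0$, densities of $Y$ evolve like $a\theta$, and the measure $a\,dy$ is preserved. With $\|\theta\|^2=\int a\theta^2dy$, we have $\frac d{ds}\|\theta\|^2=-2\kappa\int a|\nabla\theta|^2$. The drift $\kappa\nabla\log a$ is $O(\rho_J^{2\beta})$.

\subsection{Motion of Two Particles}
Let $Y,Y'$ solve (\ref{par}) in $\R^2$ with independent Brownian motions. Put $Z=Y-Y'$ and $\delta_j(t)=b_j(t,Y_t)-b_j(t,Y'_t)$. Let $\cF_s$ be generated by the Brownian motions up to time $s$ and by the pieces whose cubes meet $\{x_1\le s\}$.

Fix a small scale $r\ge r_0$, and put $H=r^\vartheta$. Note that $\kappa\le r^\xi$, and that $\rho_J$ and $\rho_*$ are at most $r^{\xi/(1+\alpha)}$.

When discussing mode $j$ at time $t$, write $t_-=t-4\rho_j$. The field $w_j(t,\cdot)$ is centered, and is independent of $\cF_{t_-}$, of $v_{j-1}$ and of the Brownian motions. The point
\[
\hat Y=Y_{t_-}+4\rho_jb(t_-,Y_{t_-})+\sqrt{2\kappa}\,(B_t-B_{t_-})
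\]
is independent of $w_j(t,\cdot)$. Since $b$ is bounded in $C^\beta$, we have $Y_t-\hat Y=O(\rho_j^{1+\beta})$ in conditional $L^p$. Replace $(Y_t,Y'_t)$ in $\delta_j$ either by $(\hat Y,\hat Y')$ or by $(\hat Y,\hat Y-Z_{t_-})$. The part linear in $w_j$ then has conditional mean zero, and we obtain
\be
\big|E[\delta_j(t)\,|\,\cF_{t_-}]\big|\le C\min\Big\{\rho_j^{2\beta},\ \rho_j^{2\beta-1}|Z_{t_-}|+\rho_j^{\beta-1}E\big[|Z_t-Z_{t_-}|\,\big|\,\cF_{t_-}\big]\Big\}. \label{drift}
\ee

\begin{lem}\label{inc}
Let $p\ge2$, let $r$ be small depending on $p$, and let $s\le t\le s+4H$. Conditionally on $\cF_s$,
\[
\|Z_t-Z_s\|_p\le C_p(t-s)^{1/2}\max(r,|Z_s|)^{1/2+\beta}.
\]
\end{lem}

\nit{\it Proof:} On $[s,s+4H]$, let
\[
R=r+\sup\|Z_t\|_p,\qquad\Omega=\sup\|Z_t-Z_{t'}\|_p/|t-t'|^{1/2}.
\]
Both are finite. We have $\|\delta_j\|_p\le Cm_j$, where $m_j=\rho_j^\beta\min(1,R/\rho_j)$.

Integrate $\delta_j$ over an interval of length $h$. The first $4\rho_j$ units of time contribute at most $C\sqrt{h\rho_j}\,m_j$. On the rest, subtract $E[\delta_j(t)|\cF_{t_-}]$. The differences form martingale increments along each arithmetic progression of step $4\rho_j$. By Burkholder's inequality they also contribute at most $C\sqrt{h\rho_j}\,m_j$. Since $\beta<1/2$, we have $\sum_j\sqrt{\rho_j}\,m_j\le CR^{1/2+\beta}$.

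By (\ref{drift}), the conditional means sum to at most $C(R^{2\beta}+R^{\beta-1/2}\Omega)$. The Brownian motions and the drift $\kappa\nabla\log a$ contribute at most $C\sqrt h\,r^{1/2+\beta}$. Hence
\[
\Omega\le CR^{1/2+\beta}+CH^{1/2}R^{\beta-1/2}(R^{1/2+\beta}+\Omega).
\]
As $H^{1/2}R^{\beta-1/2}\le r^c$, we get $\Omega\le CR^{1/2+\beta}$. Then $R\le r+|Z_s|+Cr^cR$, and the lemma follows. \hfill$\Box$

\medskip
For a vector $v$ near $e_1$, let $\hat v=v/(v\cdot e_1)$ and identify $z\in\R^2$ with $(0,z)$. Define
\[
D_j(z,v)=\int_\R F'(v)\big[C_j(t\hat v)-C_j(t\hat v+z)\big]F'(v)^T\,dt .
\]
Then $|D_j|\le C\rho_j^\xi\min(1,|z|^2/\rho_j^2)$. Put $D=\sum_{j\in\Z}D_j$ and $\mathcal L_v=2\kappa\Delta+\ep^2D(z,v):\nabla^2$. For $v=e_1$,
\[
D=c\int_{\R^2}(1-\cos k\cdot z)\Big(I-\frac{k\otimes k}{|k|^2}\Big)|k|^{-3-2\alpha}\,dk .
\]
This matrix is isotropic, divergence free and homogeneous of degree $\xi$.

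For general $v$, let $\pi_v$ be the projection onto $v^\perp$, and let $|z|_v=|\pi_vz|$. We have $\pi_vF'(v)w=\pi_vw/(v\cdot e_1)$. So by isotropy, with $c(v)$ comparable to one,
\be
D:\nabla^2\,U(|z|_v)=c(v)\,t^{-1}\big(t^{1+\xi}U'(t)\big)'\quad\text{at }t=|z|_v \label{rad}
\ee
for any function $U$ of one variable.

\begin{lem}\label{gen}
Let $u(z,v)$ vanish for $|z|\ge2r$, with $|\nabla_z^m\nabla_v^nu|\le r^{-m}$ for $m+n\le3$. Let $j_H$ be the largest $j$ with $\rho_j\ge H$. Put $\bar v_t=v_{j_H}(t,Y_t)$ and $v_t=v(t,Y_t)$. Conditionally on $\cF_s$, for $s\le s'\le s+1$,
\begin{multline*}
\Big|E\,u(Z_{s'},\bar v_{s'})-u(Z_s,\bar v_s)-\int_s^{s'}E\,(\mathcal L_{v_t}u)(Z_t,v_t)\,dt\Big|\\
\le Cr^{c-\gamma}\int_s^{s'}P(|Z_t|\le4r)\,dt+Cr^c1_{\{|Z_s|\le4r\}}+Cr^{10}.
\end{multline*}
\end{lem}

\nit{\it Proof:} By It\^o's formula, the drift of $u(Z,\bar v)$ is $2\kappa\Delta u+\sum_j\nabla u\cdot\delta_j$, plus two kinds of terms. Those containing $\nabla_vu$ are $O(H^{\beta-1})$, and the one containing $\kappa\nabla\log a$ is $O(\rho_J^{2\beta}/r)$. The modes $j\le j_H$ also contribute $O(H^{\beta-1})$. All of these are $O(r^{c-\gamma})$ and vanish unless $|Z|\le2r$. The same holds for the terms $D_j:\nabla^2u$ with $j\le j_H$ or $j>J$, and for the effect of replacing $\bar v$ by $v$ in $2\kappa\Delta u$. It remains to compare
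\[
I_j=\nabla u\cdot\delta_j\quad\text{with}\quad I_j'=\ep^2D_j:\nabla^2u,\qquad j_H<j\le J .
\]

We use Lemma \ref{inc} with a large fixed $p$. It shows that over a time at most $4H$, $Z$ moves by more than $\frac13\max(r,|Z|)$ with probability $O(r^{20})$.

Both $I_j$ and $I_j'$ are $O(\rho_j^{\beta-1})$. So the times $t\le s+4\rho_j$, summed over $j$, contribute at most $CH^\beta(1_{\{|Z_s|\le4r\}}+r^{20})$. At later times, condition on $\cF_{t_-}$. The event $|Z_{t_-}|>3r$ contributes $O(r^{10})$ in total, and $P(|Z_{t_-}|\le3r)\le2P(|Z_t|\le4r)$. It therefore suffices to bound the conditional means of $I_j-I_j'$, on the event $|Z_{t_-}|\le3r$, by numbers whose sum is $O(r^{c-\gamma})$. We may freeze the second argument of $u$ in $I_j$ at $\bar v_{t_-}$, at a cost $O(H^{\beta-1}\rho_j^\beta)$.

{\it Modes outside $[r^{1+\eta},r^{1-\eta}]$.} Write $\nabla u(Z_t)$ as $\nabla u(Z_{t_-})$ plus an increment. By Lemma \ref{inc} and (\ref{drift}), the conditional mean of $I_j$ is at most
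\[
Cr^{2\beta-1}\min\big\{(\rho_j/r)^{2\beta},\,(r/\rho_j)^{1/2-\beta}\big\}.
\]
The same bound holds for $I_j'$. The sum over these modes is $O(r^{2\beta-1+c\eta})$, which suffices because $\alpha-\beta$ is much smaller than $\eta$.

{\it Modes in $[r^{1+\eta},r^{1-\eta}]$.} There are $O(\log(1/r))$ of these, and they satisfy $\rho_j\ge\rho_*$. In this step, error terms are measured in conditional $L^p$ and may hide a factor $r^{-C\eta}$. Let $w$ be the sum of the pieces of $w_j$ whose cubes meet $\{x_1=t\}$. Let $\tilde Y,\tilde Y'$ be the trajectories on $[t_-,t]$ with $w$ removed from the flow, and with the same starting points and Brownian motions. They are independent of $w$.

The quantity $d=\sup|Y-\tilde Y|$ satisfies $d\le C\rho_j(d^\beta+\rho_j^\beta)$, so $d\le C\rho_j^{1+\beta}$. Put $v_*=v(t_-,Y_{t_-})$ and $P=F'(v_*)$. At all points involved, $v$ and $v_{j-1}$ are within $O(r^\beta)$ of $v_*$. Inserting the bound on $d$ into the equation once more gives
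\[
Y_t-\tilde Y_t=\zeta+O(r^{1+\beta+\beta^2}),\qquad\zeta=\int_{t_-}^tPw(\tau,\tilde Y_\tau)\,d\tau .
\]
The same holds for $Y'$, with a corresponding $\zeta'$.

As a function of the two positions, $I_j$ has first and second derivatives $O(r^{\beta-2})$ and $O(r^{\beta-3})$. Taylor's formula at $(\tilde Y_t,\tilde Y'_t)$ gives, with error $O(r^{2\beta-1+\beta^2})$,
\begin{align*}
I_j={}&\nabla u\cdot\big(b_j(\tilde Y)-b_j(\tilde Y')\big)+\nabla u\cdot P\big(\zeta\cdot\nabla w(\tilde Y)-\zeta'\cdot\nabla w(\tilde Y')\big)\\
&+\nabla^2u:(\zeta-\zeta')\otimes P\big(w(\tilde Y)-w(\tilde Y')\big).
\end{align*}
Now average over $w$ alone. In the first term, both values of $b_j$ have mean $\frac12\ep^2F''(v_*):C_j(0)+O(r^{3\beta})$, so the main parts cancel. In the other two terms, use
\[
\tilde Y_t-\tilde Y_\tau=(t-\tau)F(v_*)+O(r^{1+\beta}),
\]
and the same relation for $\tilde Y'$. The two parts of the second term then have equal means, up to $O(r^{3\beta-1})$, because the covariance is translation invariant. Up to the same error, the third term has mean
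\[
\ep^2\nabla^2u:\int_0^\infty P\big[2C_j(\tau\hat v_*)-C_j(\tau\hat v_*+\tilde Z_t)-C_j(\tau\hat v_*-\tilde Z_t)\big]P^T\,d\tau .
\]
This equals $\ep^2D_j(\tilde Z_t,v_*):\nabla^2u$. Finally, replacing $\tilde Z_t$ by $Z_t$, and both $v_*$ and $\bar v_{t_-}$ by $v_t$, costs $O(r^{c-\gamma})$. \hfill$\Box$

\begin{lem}\label{coll}
There are constants $C_1,K_1,T$ with the following property. Let $C_1^2r_0\le\ell\le\ep^{K_1}$, $h_\ell=T\ep^{-2}\ell^\gamma$ and $\ell/4\le|Z_s|\le\ell/2$. Then
\[
\frac1{h_\ell}\int_s^{s+h_\ell}P(|Z_t|\le C_1r_0\,|\,\cF_s)\,dt\ge c\,(r_0/\ell)^2 .
\]
\end{lem}

\nit{\it Proof:} Fix $\nu>0$ smaller than $\gamma$ and than the exponent $c$ in Lemma \ref{gen}. Let $U_0(t)=t^{-\xi}-t^{\nu-\xi}$, so that $t^{-1}(t^{1+\xi}U_0')'=\nu(\xi-\nu)t^{\nu-2}$. Take a smooth dyadic partition of unity $\chi(z/r)$, supported in annuli. Define
\[
u_r=\chi(z/r)\,U_0(|z|_v/\ell),\qquad u=\sum_{r_0\le r\le M\ell}u_r,
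\]
where $M$ is a large constant.

Put $\tau=\ep^{-2}\ell^\gamma$ and $n(z)=\max(|z|,r_0)/\ell$. The Laplacian of $|z|_v^{-\xi}$ is positive for $v$ near $e_1$. The remaining molecular term is $O((r_0/|z|)^\xi)$ relative to the right side of (\ref{rad}). Hence, for large $C_1$,
\be
\tau\mathcal L_vu\ge c\,n^{\nu-2}-C(\ell/r_0)^21_{\{|z|\le C_1r_0\}}-CM^{\nu-2}, \label{sub}
\ee
where $c,C$ do not depend on $M$.

Apply Lemma \ref{gen} to each $u_r$, whose size is $C((r/\ell)^{-\xi}+(r/\ell)^{\nu-\xi})$. After multiplication by $\tau$, the integrands in the error terms sum to at most $C_M\ep^{-2}\ell^cn^{\nu-2}$. For large $K_1$ this is absorbed by the first term of (\ref{sub}). The other errors are $O(C_M\ell^c)$.

Let $m(t)$ be the conditional mean at time $s+t\tau$ of $\sum_ru_r(Z,\bar v)$, each $u_r$ with its own $\bar v$. This sum is at most $Cn^{-\xi}$, and $m(0)\ge U_0(1/2)>0$. Put $q=(2-\nu)/\xi>1$. By Jensen's inequality, for $t\le T$,
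\[
m(t)\ge U_0(1/2)-C_M\ell^c-CTM^{\nu-2}-C\mathcal I+c\int_0^tm_+^q ,
\]
where
\[
\mathcal I=(\ell/r_0)^2\int_0^TP(|Z_{s+t\tau}|\le C_1r_0\,|\,\cF_s)\,dt .
\]
Choose $T$ so that the solution of $m'=cm^q$ with $m(0)=U_0(1/2)/2$ blows up before time $T$. Then choose $M$ large. Since $m$ is bounded, $\mathcal I\ge c$. \hfill$\Box$

\subsection{Dissipation}
For a solution $\theta$ of (\ref{par}), put $\cD(A)=\kappa\int_Aa|\nabla\theta|^2$. Let $T_{s,t}$ be the solution operator on the torus.

\begin{lem}\label{diss}
Let $\ell$ and $h=h_\ell$ be as in Lemma \ref{coll}, and let $\theta(s)=g$ be $\cF_s$-measurable. For each square $q$ of side $\ell$ there is a random variable $X_q$ with
\[
0\le X_q\le C\Var_qg,\qquad E[X_q\,|\,\cF_s]\ge c\Var_qg .
\]
For disjoint squares contained in a set $A$ with unit neighborhood $A^+$,
\[
\sum_qX_q\le C\,\cD([s,s+h]\times A^+).
\]
\end{lem}

\nit{\it Proof:} Let $P^v_{y,y'}$ be the law of the two particles started from $y,y'$ at time $s$, with the flow held fixed. Let $\mathcal A$ be the event that neither moves farther than $1/2$ before time $s+h$. Define
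\[
X_q=\frac1{hr_0^2}\int_s^{s+h}\!\!\iint_{q\times q}|g(y)-g(y')|^2\,P^v_{y,y'}(|Z_t|\le C_1r_0,\ \mathcal A)\,dy\,dy'\,dt .
\]
Since $a\,dy$ is preserved, $Y'_t$ lies in a given disk of radius $C_1r_0$ with a probability whose integral in $y'$ is at most $Cr_0^2$. This gives $X_q\le C\Var_qg$.

We have $P^v(\mathcal A^c)\le Ce^{-c/\kappa}$, which is negligible compared with $r_0^2$. The integral of $|g(y)-g(y')|^2$ over pairs in $q$ with $\ell/4\le|y-y'|\le\ell/2$ is at least $c\ell^2\Var_qg$. So Lemma \ref{coll} gives the lower bound on the mean.

For the last assertion, split $g(y)-g(y')$ into
\[
g(y)-\theta(t,Y_t),\qquad\theta(t,Y_t)-\theta(t,Y'_t),\qquad\theta(t,Y'_t)-g(y').
\]
When $Y_s$ is distributed according to $a\,dy$, the process $\theta(t,Y_t)$ is a backward martingale with bracket $2\kappa\int|\nabla\theta|^2$. On $\mathcal A$, only the part of its stochastic integral inside $A^+$ is involved. Integrating out the other particle as above, the first and third differences contribute at most $C\cD$. The pair $(Y_t,Y'_t)$ has bounded density, so the second contributes at most $Cr_0^2\cD/(\kappa h)$. Finally $r_0^2/\kappa=\ep^{-2}r_0^\gamma\le Ch$. \hfill$\Box$

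\medskip
\nit{\it Proof of Proposition \ref{sweep}:}

{\it Step 1: point sources.} For dyadic $\ell$, let $\Pi$ be the orthogonal projection in $L^2(a(s,y)dy)$ onto functions that are constant on grid squares of side $\ell$. Summing Lemma \ref{diss} over the torus gives
\be
E\big[\|T_{s,s+h_\ell}g\|^2\,\big|\,\cF_s\big]\le\|g\|^2-c\|(1-\Pi)g\|^2 . \label{contr}
\ee
Let $a\theta$ be a unit point mass at time $-3$, and let $e(s)=E\|\theta(s)\|^2$. Then $\|\Pi\theta\|^2\le C\ell^{-2}$, so
\[
e(s+h_\ell)\le(1-c)e(s)+C\ell^{-2}.
\]
Nash's inequality gives $e\le Cr_0^{-2}$ after time $r_0^2/\kappa$. For a large constant $C'$, a bounded number of steps of length $h_\ell$ improves the bound $C'(\ell/2)^{-2}$ to $C'\ell^{-2}$. Iterate from $\ell$ of order $r_0$ up to a dyadic $\ell_1$ of order $\ep^{K_1}$, where we also require $K_1\gamma\ge4$. The times are geometrically summable. Integrating over the position of the point mass, we find that the solution operator $T_0$ over a time $Ch_{\ell_1}$ satisfies $E\|T_0\|_{HS}^2\le C\ell_1^{-2}$.

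{\it Step 2: finite rank.} Take $N=\lceil1/\ep\rceil$ further steps of length $h_{\ell_1}$, with operators $T_i$ and projections $\Pi_i$. These end before time $-2$. By (\ref{contr}), the product
\[
\mathcal S=T_N(1-\Pi_N)\cdots T_1(1-\Pi_1)T_0
\]
satisfies $E\|\mathcal S\|_{HS}^2\le C(1-c)^N\ell_1^{-2}$. It differs from $T_N\cdots T_0$ by an operator of rank at most $n=CN\ell_1^{-2}$. Hence, except with probability $e^{-c/\ep}$, there is an $\cF_{-2}$-measurable space $\mathcal H$ of initial data, of dimension at most $n$, such that
\be
\|T_{-3,-2}\,g\|^2\le\lambda\|g\|^2\quad\text{for }g\perp\mathcal H,\qquad\lambda=e^{-c/\ep}. \label{rank}
\ee

{\it Step 3: all data in $\mathcal H$ at once.} Let $A_k=(-k,k)^2$. Choose $\ell_2$, a fixed power of $\ep$, so small that $[-2,-1]$ contains $m\ge n/\ep^2$ steps $s_i=-2+ih_{\ell_2}$. For $g\in\mathcal H$ and $\theta(s)=T_{-3,s}g$, define the quadratic forms
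\[
M_i(g)=\lambda\|g\|^2+\cD([-2,s_i]\times A_3).
\]
They increase with $i$, and lie between $\lambda\|g\|^2$ and $2\|g\|^2$. So their determinant can double at most $Cn/\ep$ times.

Say that step $i$ fails if $\Var_{A_2}\theta(s_i)>\Gamma M_i(g)$ for some $g\in\mathcal H$. In that case, choose such a $g$ in an $\cF_{s_i}$-measurable way. By chaining overlapping squares, some $q\subset A_2$ of side $\ell_2$ has $\Var_q\theta(s_i)\ge\ell_2^C\Var_{A_2}\theta(s_i)$. The two bounds on $X_q$ in Lemma \ref{diss} show that $X_q\ge c\Var_q\theta(s_i)$ with conditional probability at least $c$. If $\Gamma$ is a large enough power of $1/\ep$, this event implies $M_{i+1}(g)\ge2M_i(g)$, and so the determinant doubles. Hence all $m$ steps fail with probability at most $e^{-cm}$.

Combining a step that does not fail with (\ref{rank}), we obtain $s_*\in[-2,-1]$ such that every solution satisfies
\be
\Var_{A_2}\theta(s_*)\le\ep^{-C}\big(\cD([-2,-1]\times A_3)+\lambda\|\theta(-3)\|^2\big). \label{section}
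\ee

{\it Step 4: return to three dimensions.} Let $g$ have mean zero on $B_{12}$, and put $h=Lg$ and $\cE=\cE_{B_{12}}(g)$. Then $\kappa\|g\|_2^2\le C\cE$. The modes $j>J$ have a potential $\Psi_<$ with $|\Psi_<|\le C\kappa$ and $|\nabla\Psi_<|\le C$. Thus
\[
\dv(vg)=\dv G+h,\qquad G=-\kappa\nabla g-\Psi_<\times\nabla g .
\]
The interior estimate $\kappa\|\nabla^2g\|_2\le C(\|\nabla g\|_2+\|h\|_2)$ gives $\kappa^{-1}\|G\|_2^2+\kappa\|\nabla G\|_2^2\le C\cE$ on $Q_5$.

Put $\tilde g=g-G_1/a$. Since $|\nabla a|\le C/\kappa$, we have $\|\tilde g-g\|_2^2+\kappa\|\nabla\tilde g\|_2^2\le C\cE$. Moreover
\[
\dv(v\tilde g)=\nabla_y\cdot(G_\perp-bG_1)+h .
\]
So $\tilde g$ solves the parabolic equation (\ref{par}) with an added source $\nabla_y\cdot\tilde G+h$, where $\kappa^{-1}\|\tilde G\|_2^2\le C\cE$.

Since $|b|\le C\ep^{1/2}$, slowly shrinking cutoffs $\zeta(s,y)$ satisfy $\partial_s\zeta+b\cdot\nabla_y\zeta\le0$. For any solution $e$ with this source, they give
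\be
\frac d{ds}\int a\zeta^2e^2+\kappa\int a\zeta^2|\nabla_ye|^2\le C\int\zeta^2e^2+C\int_{\{\zeta>0\}}\kappa e^2+\kappa^{-1}|\tilde G|^2+h^2 . \label{cone}
\ee
Choose $s_0\in(-4,-3)$ with $\int_{A_4}\tilde g(s_0)^2\le\int_{Q_5}\tilde g^2$. Let $\theta$ solve (\ref{par}) with data $\tilde g(s_0)1_{A_4}$ at time $s_0$. Then (\ref{cone}), applied to $e=\tilde g-\theta$, gives
\[
\sup_{s_0\le s\le1}\int_{A_3}|\tilde g-\theta|^2+\cD([-2,-1]\times A_3)\le C\cE .
\]
Now use (\ref{section}), and then (\ref{cone}) without source for $\theta$ minus its mean on $\{s_*\}\times A_2$. This yields
\[
\Var_{Q_1}g\le\ep^{-C}\big(\cE+\lambda\Var_{B_{12}}g\big),
\]
and the proposition follows. \hfill$\Box$

\section{Mixing in the Full Flow}
Sweeping fails near the zeros of $V$. Their dimension should be $3-3\alpha$, which equals two for the Kolmogorov spectrum, so we must show that they do not form barriers. This is where $\alpha\ge1/3$ is used. The next lemma adapts the argument of \cite{Ta}.

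\begin{lem}\label{polar}
For each $p>0$ there is $c_p>0$ such that, for every unit segment $I$, every $\Lambda\ge1$ and every deterministic $\Lambda$-Lipschitz $U:I\to\R^3$,
\[
P\big(\min_I|U+V^{0,1}|\le c_p\Lambda^{-1/2}\big)\le p .
\]
\end{lem}

\nit{\it Proof:} Let $\osc J$ be the diameter of $V^{0,1}(J)$. Call a dyadic interval $J\subset I$ flat if $\osc J\le\delta|J|^\alpha$.

Fix a point of $I$, and consider $N$ intervals containing it, with lengths $2^{-k-in}$ for $1\le i\le N$. For each of them, the scales within a factor $2^{n/2}$ of its length contribute an oscillation at most $\delta|J|^\alpha/2$ with probability at least $p(\delta)>0$. This bound is uniform in $n$, by Anderson's inequality and the positivity of Gaussian small balls. These $N$ events are independent. The other scales contribute at most $C2^{-cn}|J|^\alpha$ in mean. Choose $N$ large and then $n$ large. We find $m=m(\delta)$, independent of $k$, such that with probability at least $1-\delta^2$ the point lies in a flat interval of length between $2^{-k-m}$ and $2^{-k}$.

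Partition $I$ into the maximal flat intervals in this range and the remaining intervals of length $2^{-k-m}$. We have $3\alpha\ge1$ and $E(\osc J)^6\le C|J|^{6\alpha}$. So Cauchy--Schwarz gives $E\sum(\osc J)^3\le C\delta$. The $\tau$-neighborhood of $(U+V^{0,1})(I)$ therefore has mean volume at most
\[
C\big(\delta+\Lambda^34^{-k}+\tau^32^{k+m}\big).
\]
This is at most $C\delta$ if $2^{-k}$ is of order $\delta^{1/2}\Lambda^{-3/2}$ and $\tau=c(\delta)\Lambda^{-1/2}$.

The spectral density of $\Psi^{0,1}$ is comparable to $(1+|k|)^{-5-2\alpha}$. So the Cameron--Martin space of $V^{0,1}$ contains all curls of test functions, and in particular fields equal to any given constant on $I$. Hence on $I$ we may write $V^{0,1}=V'+\zeta$, where $\zeta$ is a nondegenerate Gaussian vector independent of $V'$. The probability that the neighborhood contains $0$ is then at most $C$ times its mean volume. \hfill$\Box$

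\medskip
\nit{\it Proof of Proposition \ref{poin}:}

Fix $\delta\le1/100$ with $(2C_0+13)\delta<1/4$, and put $\eta=\delta/1000$. For small dyadic $\ell\ge\kappa^{3/5}$, consider the following three statements about the region $Q_3$.
\begin{itemize}
\item[(i)] $|V|\le\ell^{-\eta}$, $|V^{\rho_*,\ell}|\le\ell^{\alpha-\eta}$, and $|\nabla^mV^{\ell,1}|\le\ell^{\alpha-\eta-m}$ for $1\le m\le4$.
\item[(ii)] Let $x\in(\ell/4)\Z^3\cap Q_2$ and $\nu=|V^{\ell,1}(x)|$. If $\nu\ge\ell^{\alpha-3\eta}$, call $B=B_\ell(x)$ a {\it fast} ball. Then for every fast ball and all $g$,
\[
\Var_Bg\le\ell^{1/2}(\nu\ell^{-\alpha})^{C_0}\cE_{12B}(g)+e^{-c\ell^{-3\eta}}\Var_{12B}g .
\]
\item[(iii)] Each grid cube $q\subset Q_2$ of side $\ell$ contains a point $x_q$, such that for adjacent cubes, $x_q$ and $x_{q'}$ are joined in $3q$ by a path on which $|V|\ge\ell^{\alpha+2\eta}$.
\end{itemize}
All three hold except with probability $Ce^{-\ell^{-c}}$, as we now check.

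Statement (i) follows from Gaussian tail bounds. For (ii), condition on $V^{\ell,1}$, rotate, and rescale lengths by $\ell$ and velocities by $\nu$. By (i), this produces the setting of Proposition \ref{sweep}, with $\ep=\ell^\alpha/\nu\le\ell^{3\eta}$, diffusivity $\kappa/(\ell\nu)$ and cutoff $\rho_*/\ell$. The change of time scale gives a factor $\ell/\nu\le\ell^{1/2}$.

For (iii), take a dyadic $\tilde\ell$ of order $\ell^{1+\eta}$, and condition on $V^{\tilde\ell,1}$, which obeys the gradient bound in (i). Call an edge of $\tilde\ell\Z^3$ open if $|V^{0,1}|\ge c_p\tilde\ell^{\alpha+\eta/2}$ along it. By Lemma \ref{polar}, each edge is open with probability at least $1-p$, and the dependence has finite range. For small $p$, the open edges dominate Bernoulli percolation of density $0.99$ \cite{LSS}. In supercritical percolation, a cube of $n^3$ sites contains a crossing cluster, and no other cluster of diameter $n/4$ or more, except with probability $Ce^{-cn}$ \cite[Section 7.4]{Gr}. Apply this to the cubes $q$ and $3q$. Finally $\rho_*\le\ell^{10/9}$, so $|V-V^{0,1}|\le\ell^{\alpha+2\eta}$ with the required probability. This proves (iii).

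Let $\ell_*$ be the largest dyadic number, below a small fixed constant, such that (i)--(iii) hold for all dyadic $\ell\in[\kappa^{3/5},\ell_*]$. Then $P(\ell_*<\ell)\le Ce^{-\ell^{-c}}$. We shall prove that $\cC\le C\ell_*^{-C}$.

{\it A chaining inequality.} Let $Q$ be a cube of side $\lambda$, made of grid cubes $q$ of side $\ell_1\le\ell_*$. Let $\ell_2\ge\kappa^{3/5}$ be dyadic and of order $\ell_1^{1+20\eta}$. Since $20\alpha-3>2$, statement (i) shows that the paths in (iii) at scale $\ell_1$ are covered by chains of overlapping fast balls $B$ of radius $\ell_2$. Compare the mean of $g$ on each $q$ with its mean on a ball containing $x_q$. Then compare any two balls along a chain of at most $C(\lambda/\ell_2)^3$ balls. This gives
\be
\Var_Qg\le C(\ell_1/\ell_2)^3\sum_q\Var_qg+C(\lambda/\ell_2)^6\sum_B\Var_Bg . \label{chain}
\ee

{\it Slow cubes.} Fix a dyadic $\ell_0\le\ell_*$, a constant $m$ and an exponent $K$. Define the measure
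\[
d\mathfrak m=\big(\kappa|\nabla g|^2+|Lg|^2+\ell_0^K|g-m|^2\big)\,dx .
\]
If the constant bounding $\ell_*$ is small depending on $K$, then (ii) at scales $\ell\le\ell_0$ implies
\be
\Var_Bg\le\ell^{1/2}(\nu\ell^{-\alpha})^{C_0}\,\mathfrak m(12B). \label{fast}
\ee
Call a grid cube of side $\ell$ {\it slow} if $|V|\le\ell^{\alpha-4\eta}$ somewhere in it. By (i), any other cube of side $\ell\ge\kappa^{3/5}$ lies in the fast ball of radius $\ell$ with the same center. We claim that every slow cube $Q$ of side $\ell\le\ell_0$, with $3Q\subset Q_2$, satisfies
\be
\Var_Qg\le\ell^{1/4}\,\mathfrak m(3Q). \label{slow}
\ee

For $\ell\le\kappa^{0.58}$ this is the molecular inequality. For larger $\ell$ we use induction. Apply (\ref{chain}) with $\ell_1$ of order $\ell^{1+\delta}$, so that $\ell_2\ge\ell^{1+2\delta}\ge\kappa^{3/5}$. By (i), $|V|\le C\ell^{\alpha-4\eta}$ on $3Q$. Hence the factor $\nu\ell^{-\alpha}$ in (\ref{fast}), taken at the radius $\ell_1$ or $\ell_2$ of each fast ball that occurs, is at most $\ell^{-2\delta}$.

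By (\ref{fast}) and bounded overlap, the fast balls, and the cubes $q$ that are not slow, contribute at most $C\ell^{1/2-(2C_0+12)\delta}\mathfrak m(3Q)$. By induction, the slow cubes $q$ contribute at most $C\ell_1^{1/4-60\eta}\mathfrak m(3Q)$. Our choice of $\delta$ and $\eta$ makes both coefficients $o(\ell^{1/4})$. This proves (\ref{slow}).

{\it The unit scale.} Let $t\in[1,3/2]$ be a multiple of $\ell_0$. Apply (\ref{chain}) to $Q_t$ with $\ell_1=\ell_0$, and use (i), (\ref{fast}) and (\ref{slow}). We get
\[
\Var_{Q_t}g\le\ell_0^{-C_2}\,\mathfrak m(Q_{t+16\ell_0}),
\]
where $C_2$ does not depend on $K$. If $\ell_0\le\kappa^{0.58}$, this bound follows directly from the molecular inequality. Take $K=C_2+1$, and let $m$ be the mean of $g$ on the larger cube. Then
\[
\Var_{Q_t}g\le\ell_0^{-C_2}\cE_{Q_2}(g)+\ell_0\Var_{Q_{t+16\ell_0}}g .
\]
Iterate this from $t=1$, with $\ell_0=2^{-k}\ell_*$ for $k=0,1,\dots$. The cubes stay inside $Q_{3/2}$. The product of the factors $\ell_0$ decays faster than any exponential in $k$. Hence $\Var_{Q_1}g\le C\ell_*^{-C_2}\cE_{Q_2}(g)$, which completes the proof. \hfill$\Box$

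\section{Conclusions}
The spreading speed of KPP and ignition fronts in a frozen Gaussian flow with Kolmogorov spectrum has been determined up to constants, for all P\'eclet numbers at least one and all Damk\"ohler numbers. Fast reactions travel at the larger of the rms velocity and the laminar speed, with no logarithmic correction. Slow reactions travel as they would with an eddy diffusivity of order one, whatever the molecular diffusivity. At fixed chemistry, the linear law for random shears is replaced by a square root law.

Only the order of the speed is identified, and convergence of $c^*(A)/\sqrt A$ is not proved. For $\alpha<1/3$, Section 3 does not suffice, because the zeros of the flow are too numerous for Lemma \ref{polar}. The limit $\kappa\to0$ in one fixed smooth flow lies outside the range $\rho_*^{1+\alpha}\le\kappa$ and remains open. Invariant tori should prevent a bound like Proposition \ref{poin} there, and one would need to show that the chaotic region between them percolates.

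\end{document}
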